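\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dist}{dist}

\title{A classification of distance-regular graphs\\ with small spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there is an absolute constant $\varepsilon>0$ such that every distance-regular graph of degree $k$ with second largest eigenvalue $\theta_1>(1-\varepsilon)k$ belongs to one of ten classical families. Thus all other distance-regular graphs are uniform expanders, whatever their diameter. Along the way we classify, up to finitely many exceptions, the distance-regular graphs of diameter at least three with $\mu\geq 2$ and $\theta_1+1\geq 0.9935\,b_1$. Earlier classifications under such an approximate constraint required the graph to be geometric and to satisfy further conditions.
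\end{abstract}

\section{Introduction}

This paper determines the distance-regular graphs whose second largest eigenvalue $\theta_1$ is close to the degree $k$. For graphs with $\mu\geq2$ we prove more, namely a stable version of the classification of graphs with $\theta_1=b_1-1$. No assumption is made on the diameter, the smallest eigenvalue, the clique structure or the automorphism group.

\subsection{Graphs with $\theta_1$ close to $b_1$}

The starting point is a theorem from the representation theory of distance-regular graphs.

\begin{theorem}[{\cite[Theorem 4.4.11]{BCN}}]\label{thm:classical}
A distance-regular graph of diameter $d\geq3$ with $\mu\geq2$ and $\theta_1=b_1-1$ is a Hamming graph, a Doob graph, a Johnson graph, a halved cube, a locally Petersen graph or the Gosset graph.
\end{theorem}

Kivva \cite{Kivva} replaced the equality by an inequality $\theta_1+1>(1-\varepsilon)b_1$ for \emph{geometric} graphs with smallest eigenvalue $-m$. He characterized the Johnson graphs with $\varepsilon\approx0.0065$, assuming connected neighborhood graphs and $k\geq\max(m^3,29)$. He characterized the Hamming graphs with $\varepsilon$ of order $1/(m^4d)$, assuming disconnected neighborhood graphs and $b_t,c_t\leq\varepsilon k$ for some $t$. These characterizations were the key to his proof of Babai's motion conjecture for bounded diameter. We remove the structural hypotheses and keep $\varepsilon$ absolute.

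\begin{theorem}\label{thm:stable}
There is a constant $k_0$ with the following property. Let $X$ be a distance-regular graph of diameter $d\geq3$ and degree $k\geq k_0$. If $\mu\geq2$ and
\[\theta_1+1\geq(1-0.0065)\,b_1,\]
then $X$ is a Hamming graph, a Doob graph, a Johnson graph, a halved cube, a folded cube, a folded Johnson graph or a folded halved cube.
\end{theorem}

All seven families occur. The last three are absent from Theorem~\ref{thm:classical}: for them $(\theta_1+1)/b_1$ is less than $1$ and tends to $1$.

\subsection{The spectral gap}

Kivva \cite{Kivva-gap} proved that $\theta_1\leq(1-\eta(d))k$ for graphs with a dominant distance, where $\eta(d)>0$ depends on the diameter. Pyber and Skresanov \cite{PS} proved that $\theta_1\leq(1-1/(8d^2))k$ for all distance-regular graphs. Some dependence on $d$ is necessary, as the Hamming graphs show. Our main result lists all the graphs that are responsible for it.

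\begin{theorem}\label{thm:gap}
There is an absolute constant $\varepsilon>0$ such that every distance-regular graph of degree $k$ either satisfies
\[\theta_1\leq(1-\varepsilon)k,\]
or is a polygon, a Hamming graph, a Doob graph, a Johnson graph, a halved cube, a folded cube, a folded Johnson graph, a folded halved cube, an Odd graph or a doubled Odd graph.
\end{theorem}

In each of the ten families $\theta_1/k$ comes arbitrarily close to $1$, so none can be omitted. By the standard eigenvalue bound for edge expansion, in every other distance-regular graph each set $S$ of at most half of the vertices is left by at least $\varepsilon k|S|/2$ edges. We also obtain the correct order of the gap in terms of the diameter.

\begin{corollary}\label{cor:gap}
There is an absolute constant $c>0$ such that $k-\theta_1\geq ck/d$ for every distance-regular graph of degree $k\geq3$ and diameter $d$.
\end{corollary}

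\subsection{Outline of the proofs}

We use the Euclidean representation given by the $\theta_1$-eigenspace, as developed by Terwilliger and Neumaier (see \cite[Chapters 3 and 4]{BCN}). When $\theta_1=b_1-1$, quadrangles are mapped to parallelograms. Under our hypothesis they are mapped to approximate parallelograms. In Section~\ref{sec:local} we show that this forces $X$ to be locally a grid, or to be covered by a Hamming graph, a Doob graph or a halved cube. As in \cite{Kivva}, the Bussemaker--Neumaier gap below $-2$ controls the neighborhood graphs. Our treatment of $\mu=2$ is modelled on Egawa's characterization \cite{Egawa} and on the covering theorems in \cite[\S4.3]{BCN}, \cite{Nomura} and \cite{RH}.

A proper quotient may agree with its cover up to a very large radius $e$, so no configuration of bounded size can detect it. In Section~\ref{sec:covers} we use instead the alternating sum of the vectors of an $e$-dimensional cube. This sum is exponentially short, while a shortcut in the quotient would give it a large inner product with an edge. Only the antipodal quotients survive.

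Section~\ref{sec:mu1} treats $\mu=1$. A local form of Terwilliger's multiplicity argument \cite{Ter} excludes large girth. Bounded pieces of the graph then have metrics of negative type, a condition studied for whole graphs by Koolen and Shpectorov \cite{KS}. Ramsey's theorem produces parallel edges, and these determine the first intersection numbers. The final recognition of the Odd and doubled Odd graphs is close to results of Koolen \cite{Koolen}.

\section{Preliminaries}

\subsection{Distance-regular graphs and their representations}

We follow the notation of \cite{BCN}, with $\lambda=a_1$ and $\mu=c_2$. The neighborhood of $y$ is $N(y)$, and the graph induced on it is $X(y)$. A \emph{quadrangle} is an induced $4$-cycle. If $\dist(x,y)=i$, then $C(x,y)$, $A(x,y)$ and $B(x,y)$ are the sets of neighbors of $y$ at distance $i-1$, $i$ and $i+1$ from $x$.

Write an eigenvalue as $\theta=(1-\gamma)k$ with $\gamma>0$. Its \emph{standard sequence} is determined by $u_0=1$ and
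\begin{equation}\label{eq:rec}
b_i(u_i-u_{i+1})=c_i(u_{i-1}-u_i)+\gamma k\,u_i\qquad(0\leq i\leq d),
\end{equation}
where $c_0=b_d=0$. For each $x$, the function $y\mapsto u_{\dist(x,y)}$ is a $\theta$-eigenfunction, and the matrix $(u_{\dist(x,y)})$ is positive semidefinite \cite[\S4.1]{BCN}. After rescaling, we get vectors $\bar x$ with
\[\langle\bar x,\bar y\rangle=\frac{u_i}{2\gamma},\qquad |\bar x-\bar y|^2=D_i:=\frac{1-u_i}{\gamma}\qquad\text{for } i=\dist(x,y).\]
Here $D_1=1$, so $D_i\leq i^2$. We write $D(x,y)=D_{\dist(x,y)}$ and use the identity
\begin{equation}\label{eq:four}
2\langle\bar x'-\bar x,\bar y'-\bar y\rangle=D(x,y')+D(x',y)-D(x,y)-D(x',y')
\end{equation}
without further comment. For the representation of $X$ we always take $\theta=\theta_1$. If $\eta$ is defined by $\theta_1+1=(1-\eta)b_1$, then \eqref{eq:rec} gives $D_2=2-\eta$.

\begin{lemma}\label{lem:decay}
\begin{enumerate}
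\item If $u_0,\dots,u_i>0$, then $i<d$ and $D_{i+1}-D_i\geq (k/b_i)u_i\geq u_i$.
\item Suppose that $\gamma\leq1/50$, and that $b_l\geq k/2$ and $c_l\leq b_l/8$ for $1\leq l\leq i$. Then $u_l\geq(1-3\gamma)^l$ for $l\leq i+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
By induction, $u_{i-1}>u_i$ in part 1, and the claims follow from \eqref{eq:rec}. For part 2, if $u_l\geq(1-3\gamma)u_{l-1}>0$, then
\[u_l-u_{l+1}\leq\Big(\frac18\cdot\frac{3\gamma}{1-3\gamma}+2\gamma\Big)u_l\leq3\gamma u_l.\qedhere\]
\end{proof}

\subsection{The classical families}

The Hamming graph $H(m,q)$ is the Cartesian product of $m$ copies of $K_q$. The \emph{Shrikhande graph} is the quotient of the triangular lattice by the translations by $4$ times a lattice vector. A \emph{Doob graph} is a Cartesian product of at least one Shrikhande graph with copies of $K_4$. It has the intersection numbers of some $H(m,4)$.

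The Johnson graph $J(n,m)$ has as vertices the $m$-subsets of an $n$-set, and the \emph{halved $n$-cube} has as vertices the even subsets. In both, two sets are adjacent if their symmetric difference has size $2$. Identifying complementary sets in $H(m,2)$, in $J(2m,m)$ and in the halved $2m$-cube gives the three \emph{folded} families.

The \emph{doubled Odd graph} of degree $k$ is the inclusion graph on the $(k-1)$-subsets and $k$-subsets of a $(2k-1)$-set. Identifying complementary sets gives the \emph{Odd graph}.

\begin{lemma}\label{lem:twist}
Let $Y$ be $J(2m,m)$ or a doubled Odd graph. Let $\omega$ be a permutation of the ground set with $\omega^2=1$ and with a fixed point, and let $\sigma(v)$ be the complement of $\omega(v)$. If $Y\to Y/\langle\sigma\rangle$ is two-to-one and bijective on neighborhoods, and the quotient is distance-regular, then $\omega=1$.
\end{lemma}
\begin{proof}
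Closed walks at the image of $v$ lift to walks from $v$ to $v$ or to $\sigma(v)$. In both graphs the number of closed walks of a given length does not depend on the base vertex. Hence $\dist(v,\sigma(v))$ is constant. This distance is $|v\cap\omega(v)|$ in the first case, and $2|v\cap\omega(v)|+1$ for a $(k-1)$-set $v$ in the second. Since $\omega$ has a fixed point, some such $v$ is $\omega$-invariant. So all are, and $\omega=1$.
\end{proof}

\subsection{Results from the literature}

A \emph{covering} $\pi:Y\to X$ is a surjection on vertices that maps the subgraph induced on each closed neighborhood isomorphically onto the subgraph induced on the corresponding closed neighborhood. We write $L(Z)$ for the line graph of $Z$.

\begin{theorem}[Bussemaker, Neumaier \cite{BN}]\label{thm:BN}
No graph has its smallest eigenvalue in the interval $(-2.00659,-2)$.
\end{theorem}

\begin{theorem}[Cameron et al.\ \cite{CGSS}, see {\cite[Theorem 3.12.2]{BCN}}]\label{thm:CGSS}
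A connected regular graph with more than $28$ vertices and smallest eigenvalue at least $-2$ is a complete multipartite graph $K_{n\times2}$, or the line graph of a connected graph that is regular or bipartite semiregular.
\end{theorem}

\begin{theorem}[Chung et al.\ \cite{CGTT}]\label{thm:CGTT}
A graph with maximum degree $\Delta\geq 2$ and no induced $2K_2$ has at most $5\Delta^2/4$ edges.
\end{theorem}

\begin{theorem}[{\cite[Theorem 9.1.3]{BCN}}]\label{thm:grid}
Let $X$ be a connected graph that is locally $L(K_{a,b})$, in which vertices at distance $2$ have at most $4$ common neighbors. Then $X$ is a Johnson graph, or $a=b$ and $X$ is the quotient of $J(2a,a)$ by a map $\sigma$ as in Lemma~\ref{lem:twist}, where $\omega$ has at least $8$ fixed points.
\end{theorem}

\begin{theorem}[{\cite[Propositions 4.3.6 and 4.3.9]{BCN}}]\label{thm:triangular}
A connected graph that is locally $L(K_n)$, with $n\geq 7$, is covered by the halved $n$-cube.
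\end{theorem}

\begin{theorem}[Bang, Dubickas, Koolen, Moulton \cite{BDKM}]\label{thm:BI}
For each $k\geq3$ there are only finitely many distance-regular graphs of degree $k$.
\end{theorem}

\section{Local structure when $\mu\geq2$}\label{sec:local}

In this section and the next, $X$ satisfies the hypotheses of Theorem~\ref{thm:stable}. Thus $d\geq3$, $\mu\geq2$, $\eta\leq0.0065$, and $k$ is larger than a suitable absolute constant. Here we show that $X$ looks locally like one of the graphs in Theorem~\ref{thm:classical}.

\begin{lemma}\label{lem:minus2}
Every neighborhood graph $X(y)$ has smallest eigenvalue at least $-2$.
\end{lemma}
\begin{proof}
This is Terwilliger's local eigenvalue bound \cite[Theorem 4.4.3]{BCN} combined with Theorem~\ref{thm:BN}. Indeed, if $M$ is the adjacency matrix of $X(y)$, the vectors $\bar w-\bar y$, $w\in N(y)$, have Gram matrix $(1-\frac\eta2)I+\frac{1-\eta}{2}M+\frac\eta2J$. So the eigenvalues of $M$ are at least $-1-1/(1-\eta)>-2.00655$.
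\end{proof}

\begin{lemma}\label{lem:quad}
Let $y,w,z,w'$ be a quadrangle, in this cyclic order. Then
\[|\bar y+\bar z-\bar w-\bar w'|^2=2\eta .\]
In particular $\eta\geq0$, and this vector has length less than $0.115$. Moreover:
\begin{enumerate}
\item $z$ is the only common neighbor of $w,w'$ outside $\{y\}\cup N(y)$;
\item the quantity $S(x)=D(x,y)+D(x,z)-D(x,w)-D(x,w')$ satisfies $|S(x)|<0.24$ if $\dist(x,y)=1$, and $|S(x)|<0.34$ if $\dist(x,y)=2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The squared length is $4D_1-2D_2=2\eta$. A second vertex $z_1$ as in part 1 would satisfy $|\bar z-\bar z_1|<0.23$, although $\dist(z,z_1)\leq2$. For part 2, note that $S(y)=-\eta$ and $S(x)-S(y)=-2\langle\bar x-\bar y,\bar y+\bar z-\bar w-\bar w'\rangle$.
\end{proof}

Call the graph induced on the common neighbors of two vertices at distance $2$ a \emph{$\mu$-graph}. By part 1, each vertex of a $\mu$-graph is non-adjacent to at most one other vertex of it. Equivalently, two non-adjacent vertices of $X(y)$ have $\mu-1$ or $\mu-2$ common neighbors in $X(y)$.

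\subsection{The case $\mu\geq3$}

\begin{proposition}\label{prop:mu3}
If $\mu\geq3$, then either $\mu=4$ and $X$ is locally $L(K_{a,b})$, or $\mu=6$ and $X$ is locally $L(K_n)$.
\end{proposition}
\begin{proof}
Each $X(y)$ has diameter $2$. It is not $K_{n\times2}$, since $b_1\geq c_2\geq 3$ when $d\geq3$. So $X(y)=L(Z)$, where $Z=Z(y)$ is regular or bipartite semiregular. Any two disjoint edges of $Z$ are joined by $\mu-1$ or $\mu-2$ edges, which we call their \emph{connecting edges}. Hence $\mu\leq6$, and $Z$ has no induced $2K_2$.

If $Z$ is bipartite, the neighborhoods of vertices on the same side are nested and of equal size, so $Z$ is complete bipartite. Otherwise $Z$ is regular of degree $\Delta=\lambda/2+1$. In that case $\Delta^2/2\leq k\leq5\Delta^2/4$ by Theorem~\ref{thm:CGTT}, so $\Delta$ is large.

Observe that if $y$ lies in the $\mu$-graph of $x,z$, then its neighbors in that $\mu$-graph are exactly the connecting edges of $x$ and $z$ in $Z(y)$.

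\smallskip\noindent\textbf{Case 1: $\mu=3$.} Every $\mu$-graph is a path or a triangle. We compute the average degree of the $\mu$-graphs in two ways. It equals the average number of connecting edges. For bipartite $Z$ this number is $2$. For non-bipartite $Z$ its average is at least $2(\Delta-1)(\Delta-2)/k>3/2$.

On the other hand, triangles correspond to pairs with two connecting edges that share an end. For bipartite $Z$ there are no such pairs. Otherwise each edge of $Z$ lies in at most one triangle, as three connecting edges are forbidden. So each edge forms such a pair with only $O(\Delta)$ of the $b_1\geq\Delta^2/3$ edges disjoint from it. The average degree is therefore at most $4/3+O(k^{-1/2})$, a contradiction.

\smallskip\noindent\textbf{Case 2: $\mu\geq4$.} Suppose that $Z$ is not bipartite and that a vertex $v$ is adjacent to neither end of an edge $ab$. Then all $\Delta$ neighbors of $v$ are adjacent to both $a$ and $b$, which is impossible. So every $Z$ is complete multipartite. Consequently, the neighborhood of a vertex in a $\mu$-graph is a pair of non-adjacent vertices, a path on three vertices, or a quadrangle.

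If $\mu=4$, this leaves only the quadrangle as a $\mu$-graph. Then there are always exactly two connecting edges, so $Z$ is bipartite. The sizes of its sides are determined by $k$ and $\lambda$.

If $\mu\geq5$, then $Z$ has no induced quadrangle, so it is complete. There are always four connecting edges. For $\mu=5$ the $\mu$-graphs would be $K_5$, whose neighborhoods are not quadrangles. So $\mu=6$.
\end{proof}

\subsection{The case $\mu=2$}

Throughout this subsection $\mu=2$. Two non-adjacent vertices of $X(y)$ have at most one common neighbor in $X(y)$. If they have none, they lie on a unique quadrangle through $y$. A vertex $z$ at distance $2$ from $y$ is a \emph{kite vertex} if the two vertices of $C(z,y)$ are adjacent.

\begin{lemma}\label{lem:c3}
We have $a_2=2\lambda$ and $c_3=3$.
\end{lemma}
\begin{proof}
Fix $y$. Let $P$ be the number of ordered pairs of non-adjacent vertices of $X(y)$ with a common neighbor in $X(y)$. An edge of $X(y)$ lying in $\tau$ triangles of $X(y)$ gives $\lambda-1-\tau$ kite vertices, so there are $P/2$ kite vertices. We claim that
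\begin{equation}\label{eq:P}
P=0,\qquad\text{or}\qquad P=O(k^{5/3})\ \text{ and }\ \lambda=O(\sqrt k).
\end{equation}
Indeed, a non-complete component of $X(y)$ with more than $28$ vertices is a line graph $L(Z)$. Here $Z$ has girth at least $5$, and the ends of each edge have degrees $\alpha,\beta$ with $2\leq\alpha\leq\beta$. Counting edges near a vertex of degree $\beta$ gives $k\geq\alpha\beta^2/4$. Also $\lambda\leq2\beta$, and each vertex of $L(Z)$ is the middle of at most $2\alpha\beta=O(k^{2/3})$ ordered induced paths. This proves \eqref{eq:P}. In particular $P<kb_1$, so there is a quadrangle $y,w,z,w'$.

Let $x\in N(y)\setminus\{w,w'\}$. If $x$ is adjacent to $w$ or $w'$, then $x\in A(z,y)$. Otherwise $\dist(x,z)=3$, since $\dist(x,z)\leq2$ would give $S(x)\leq1-D_2$. Thus
\begin{equation}\label{eq:A}
A(z,y)\ \text{ consists of the neighbors of $w$ and of $w'$ in }X(y),
\end{equation}
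and $a_2=2\lambda$. Taking $x\in B(z,y)$, we also get $D_3=2D_2-1+S(x)>D_2+0.7$.

Now fix $x\in B(z,y)$. The set $C(z,x)$ contains $y$, the second common neighbor of $x$ and $w$, and the second common neighbor of $x$ and $w'$. Suppose that $c_3>3$, and let $x'$ be another element. It has distance at least $2$ from $w$ and $w'$. Since $|S(x')|<0.34$, it has distance exactly $2$ from each of $y,w,w'$. So $x\in C(x',y)$ and $w,w'\in A(x',y)$. If $x'$ were not a kite vertex, then by \eqref{eq:A} both $w$ and $w'$ would be adjacent to the other element of $C(x',y)$. This is impossible, so $x'$ is a kite vertex.

There are $(kb_1-P)b_2$ choices of $(w,w',x)$, and each kite vertex arises from at most $2(2\lambda)^2$ of them. Hence $(kb_1-P)b_2\leq4P\lambda^2$. As $b_2=k-2\lambda-2>0$, this contradicts \eqref{eq:P}.
\end{proof}

\begin{lemma}\label{lem:hexagon}
Every component of $X(y)$ is complete or is a hexagon.
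\end{lemma}
\begin{proof}
Let $z$ be a kite vertex with $C(z,y)=\{v,v'\}$, and put $A=A(z,y)$. We first show:

\smallskip
$(*)$ \emph{A vertex $w\in B(z,y)$ has at most one neighbor in $A$, and such a neighbor is adjacent to $v$ or $v'$.}
\smallskip

The sets $C(z,w)$ and $C(w,z)$ have three elements each, and the edges between them form a $2$-regular bipartite graph, hence a hexagon. The first set contains $y$ and the neighbors of $w$ in $A$. In the hexagon, $y$ is adjacent to $v$ and $v'$. This proves the second assertion. Suppose that $w$ has two neighbors $p\sim v$ and $p'\sim v'$ in $A$. They have three common neighbors, namely $y$, $w$ and a vertex of the hexagon, so $p\sim p'$. Then the non-adjacent vertices $v,p'$ have the common neighbors $y,v',p$. This contradiction proves $(*)$.

For the rest of the proof, neighborhoods are taken in $X(y)$ unless we say otherwise. Let $vv'$ lie in $\tau$ triangles of $X(y)$. Exactly $2\lambda-(2\lambda-2-\tau)=\tau+2$ vertices of $A$ are adjacent to neither $v$ nor $v'$. Call them \emph{extra}. By $(*)$, all neighbors of an extra vertex lie in $A$. At most one of them is adjacent to $v$, and at most one to $v'$. Therefore
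\begin{equation}\label{eq:tau}
\lambda\leq\tau+3.
\end{equation}
If equality holds, the extra vertices form a clique, and each has exactly one neighbor in each of the two-element sets $N(v)\setminus(N(v')\cup\{v'\})$ and $N(v')\setminus(N(v)\cup\{v\})$. No vertex $p$ of the first set is adjacent to a vertex of the second, since $p$ and $v'$ have only one common neighbor.

The common neighbors in $X$ of an edge induce a disjoint union of cliques, because $\mu=2$. If some neighborhood graph has a non-complete component, then for some edge $vv'$ there are at least two cliques. Choose $y$ in a smallest one and $z$ in another. Then $\tau+1\leq\lambda/2$, so $2\leq\lambda\leq4$ by \eqref{eq:tau}.

\smallskip\noindent\textbf{Case 1: $\lambda=4$.} Here $\tau=1$ and equality holds in \eqref{eq:tau}. Two of the three extra vertices have a common neighbor $p\in N(v)$. Then $p$ is adjacent to the third as well, since otherwise they would have two common neighbors. Similarly some $p'\in N(v')$ is adjacent to all three. So the non-adjacent vertices $p,p'$ have three common neighbors, a contradiction.

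\smallskip\noindent\textbf{Case 2: $\lambda=3$.} Here $\tau=0$. Equality holds in \eqref{eq:tau} for every edge $vv'$ of $X(y)$ that lies in no triangle. By $(*)$, for such an edge:

\smallskip
$(**)$ \emph{Any two vertices outside $N(v)\cup N(v')$ that have neighbors in both $N(v)$ and $N(v')$ are extra, and so are adjacent.}
\smallskip

Let $f\sim f_1$ be the extra vertices for $vv'$, and let $p\in N(v)$ and $p'\in N(v')$ be adjacent to $f$. The vertex $f_1$ is not adjacent to both $p$ and $p'$, so we may assume that its neighbor $p_1\in N(v)$ differs from $p$. Then $p\not\sim p_1$, since otherwise $f,p_1$ have two common neighbors. So $vp$ lies in no triangle, and $(**)$ applied to $vp$ gives $p'\sim f_1$. Now $N(p')=\{v',f,f_1\}$, so $v'p'$ lies in no triangle. Applying $(**)$ to $v'p'$ gives $p\sim p_1$, a contradiction.

\smallskip\noindent\textbf{Case 3: $\lambda=2$.} A non-complete component of any $X(y)$ is a cycle of length at least $4$, and each of its edges $vv'$ has a kite vertex. The two extra vertices have all their neighbors in the four-element set $A$. If one of them were adjacent to both non-extra vertices of $A$, the other could have no neighbors. So they are adjacent to each other and complete a hexagon.
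\end{proof}

\begin{proposition}\label{prop:mu2}
If $\mu=2$, then $X$ is covered by a Hamming graph or a Doob graph.
\end{proposition}
\begin{proof}
Let $y\sim y'$. Let $K$ be the component of $X(y)$ containing $y'$, and $K'$ the component of $X(y')$ containing $y$. Each $w\in N(y)\setminus K$ lies on a unique quadrangle $y,w,w',y'$. Call $w'$ the \emph{translate} of $w$. By Lemma~\ref{lem:quad},
\begin{equation}\label{eq:translate}
|(\bar w'-\bar y')-(\bar w-\bar y)|<0.115.
\end{equation}
Distances $1$ and $2$ are represented by lengths $1$ and $\sqrt{D_2}>1.41$. So translation is injective and preserves adjacency and non-adjacency. As both graphs are $\lambda$-regular, it is an isomorphism $X(y)-K\to X(y')-K'$. Moreover, $K$ and $K'$ are both complete or both hexagons, according as the common neighbors of $y,y'$ form a clique or not.

Fix a vertex of $X$. Let $Y_0$ be the Cartesian product with a factor $K_{\lambda+2}$ for each complete component of its neighborhood graph, and a triangular lattice for each hexagon. A \emph{chart} at $v\in Y_0$ is an isomorphism $\psi$ from the closed neighborhood of $v$ to the closed neighborhood of a vertex $y=\psi(v)$.

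A chart at $v$ induces a chart $\psi'$ at each neighbor $v'$, with $\psi'(v')=\psi(v')$, as follows. On the component containing $v$, it is the unique isomorphism that agrees with $\psi$ on $v$ and on the common neighbors of $v,v'$. On the other components it is obtained from $\psi$ by translation in $Y_0$ and in $X$.

Transport $\psi$ around a triangle, or around a square formed by edges from two different factors. We return to a chart that sends $v$ to $y$, and we claim that it is $\psi$.

On a component that the cycle does not use, \eqref{eq:translate} shows that each image moves by less than $4\cdot0.115<1$, so it does not move. For a triangle in a complete factor, all three charts agree on that factor. For a triangle in a lattice factor, two adjacent vertices of the hexagon keep their images, and hence all do. Finally, let $v,v_1,v_{12},v_2$ be a square and let $c$ be a common neighbor of $v,v_1$. The image of $c$ is translated along $v_1v_{12}$ and back along $v_2v$. Three applications of Lemma~\ref{lem:quad} show that it moves by less than $1$, so it returns to itself. The images of $v_1$ and of these vertices $c$ determine the chart on their component. The same applies to $v_2$. This proves the claim.

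The graph $Y_0$ becomes simply connected when these triangles and squares are filled in. So any chart extends to a covering $\pi:Y_0\to X$.

It remains to prove periodicity. Let $v_{-2},\dots,v_2$ be consecutive points of a lattice line, and put $y_i=\pi(v_i)$. The vertices $y_0,y_2$ are opposite in a hexagon of $X(y_1)$, so there is a quadrangle $y_0,y_1,y_2,w$. Since $y_2$ is not a translate along $y_0y_1$, the vertex $w$ lies in the hexagon of $X(y_0)$ containing $y_1$. It is opposite to $y_1$, so $w=y_{-1}$. Thus $y_2$ is the second common neighbor of $y_1$ and $y_{-1}$. By symmetry, so is $y_{-2}$. Hence $\pi$ is $4$-periodic in each lattice direction, and we may replace each lattice by a Shrikhande graph.
\end{proof}

\section{Quotients of Hamming graphs, Doob graphs and halved cubes}\label{sec:covers}

We keep the hypotheses of Theorem~\ref{thm:stable} and pass from the local structure to the global one.

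\begin{proposition}\label{prop:cover}
Let $\pi:Y\to X$ be a covering, where $Y$ is a Hamming graph, a Doob graph or a halved cube. Then $X\cong Y$, or $X$ is a folded cube or a folded halved cube.
\end{proposition}
\begin{proof}
Assume that $\pi$ is not injective. Let $g$ be the least distance in $Y$ between distinct vertices with the same image, and put $e=\lfloor g/2\rfloor$. By the definition of a covering, $g\geq4$, so $e\geq2$. Lifting paths shows that $\pi$ preserves all distances that are at most $e$.

Eigenfunctions lift along $\pi$, so $\theta=\theta_1(X)$ is an eigenvalue of $Y$. Let $(u_i)$ and $(u^Y_i)$ be its standard sequences in $X$ and in $Y$. The two graphs have the same intersection numbers below level $e$, so
\[u_i=u_i^Y\qquad(i\leq e).\]

We recall the spectrum of $Y$ \cite[\S9.2]{BCN} in a convenient form. There are an integer $j\geq1$ and exchangeable random variables $\chi_1,\chi_2,\dots$ with $u^Y_i=\mathbb E(\chi_1\cdots\chi_i)$, as follows.
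\begin{itemize}
\item If $Y$ has the parameters of $H(m,q)$, then $k-\theta=qj$. Let $J$ be a random $j$-subset of $\{1,\dots,m\}$. Then $\chi_l=-1/(q-1)$ if $l\in J$, and $\chi_l=1$ otherwise. The $\theta$-eigenfunctions are sums of functions that depend on at most $j$ Cartesian factors.
\item If $Y$ is the halved $n$-cube, then $k-\theta=2j(n-j)$ with $j\leq n/2$. Let $J$ be a random $j$-subset of $\{1,\dots,n\}$. Then $\chi_l=(-1)^{|J\cap\{2l-1,2l\}|}$. The $\theta$-eigenfunctions are spanned by the characters $v\mapsto(-1)^{|J\cap v|}$ with $|J|=j$.
\end{itemize}

\noindent\textbf{Case 1: $e\geq2j$.} Fix $v\in Y$. The function
\[F(w)=u_{\dist(\pi v,\pi w)}-u^Y_{\dist(v,w)}\]
is a $\theta$-eigenfunction on $Y$ that vanishes when $\dist(v,w)\leq2j$.

If $\dist(v,w)>2j$, then $v$ and $w$ differ in more than $j$ factors, or by more than $j$ disjoint pairs. Consider the vertices obtained from $v$ by making a subset of these changes. The alternating sum of any $\theta$-eigenfunction over them is zero, and all of them except $w$ are closer to $v$. By induction $F=0$.

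So if $w\neq v$ and $\pi w=\pi v$, then $u^Y_i=1$ for $i=\dist(v,w)$. This means that $\chi_1\cdots\chi_i=1$ for every $J$. In the first setting this forces $q=2$ and $i=m$. In the second it forces $2i=n$. Hence $w$ is the complement of $v$. All fibers of $\pi$ have the same size, so $X$ is the folded graph of $Y$.

\smallskip\noindent\textbf{Case 2: $e<2j$.} We derive a contradiction. Here $j\geq2$. In the two settings, $\eta b_1=q(j-1)$ and $\eta b_1=2(j-1)(n-j-1)$, respectively. In both,
\[\gamma=(k-\theta)/k\leq3\eta<1/50.\]
It follows that $2j$, and hence $e$, is at most a tenth of the diameter of $Y$. So the intersection numbers of $Y$ satisfy $b_i\geq0.8k$ and $c_i\leq0.1k$ for $i\leq e$. By Lemma~\ref{lem:decay}, $u_{e-1}>u_e$ and
\begin{equation}\label{eq:lower}
u_e-u^Y_{e+1}\geq\gamma u_e\geq0.94^e\gamma .
\end{equation}

Define
\[T_i=\sum_{h=0}^i(-1)^h\binom ih u^Y_h=\mathbb E\prod_{l=1}^i(1-\chi_l).\]
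Then $T_1=\gamma$, and $T_i=0$ for $i>j$. For $i\leq\min(e,j)$, the ratio $T_{i+1}/T_i$ equals
\[\frac{q}{q-1}\cdot\frac{j-i}{m-i}\qquad\text{or}\qquad\frac{4(j-i)(n-j-i)}{(n-2i)(n-2i-1)},\]
respectively. In both cases it is at most $\gamma/0.8\leq1/40$. Therefore
\begin{equation}\label{eq:T}
0\leq T_i\leq 40^{1-i}\gamma\qquad(1\leq i\leq e+1).
\end{equation}

Take a geodesic of length $g$ in $Y$ whose ends have the same image. Its first $e+1$ steps join two vertices whose images have distance at most $e$. Hence $b_e(X)<b_e(Y)$.

Choose an isometric $e$-dimensional cube $Q$ in $Y$, using $e$ different factors or $e$ disjoint pairs, and let $v,v'$ be opposite vertices of $Q$. Since $b_e(X)<b_e(Y)$, there is a neighbor $w$ of $v'$ with
\[\dist(v,w)=e+1,\qquad h:=\dist(\pi v,\pi w)\in\{e-1,e\}.\]
For $f\in Q$ we have $\dist(f,w)=\dist(f,v')+1$, and $\pi$ preserves this distance unless $f=v$.

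For $f\in Y$ let $\hat f=\sqrt{2\gamma}\;\overline{\pi f}$, a unit vector, and put $a=\sum_{f\in Q}(-1)^{\dist(v,f)}\hat f$. Then
\[|a|^2=2^eT_e,\qquad|\hat w-\hat v'|^2=2\gamma,\qquad\langle a,\hat w-\hat v'\rangle=(u_h-u^Y_{e+1})-(-1)^eT_{e+1}.\]
By \eqref{eq:lower}, \eqref{eq:T} and the Cauchy--Schwarz inequality,
\[0.94^e\gamma\leq u_h-u^Y_{e+1}\leq T_{e+1}+\sqrt{2^{e+1}T_e\gamma}\leq\big(40^{-e}+2\cdot20^{(1-e)/2}\big)\gamma .\]
This is false for every $e\geq2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
If $\mu=2$, apply Propositions~\ref{prop:mu2} and~\ref{prop:cover}. Otherwise apply Proposition~\ref{prop:mu3}. For $\mu=4$, Theorem~\ref{thm:grid} and Lemma~\ref{lem:twist} show that $X$ is a Johnson graph or a folded Johnson graph. For $\mu=6$, Theorem~\ref{thm:triangular} and Proposition~\ref{prop:cover} show that $X$ is a halved cube or a folded halved cube.
\end{proof}

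\section{Proof of the spectral gap theorem}\label{sec:mu1}

Theorem~\ref{thm:stable} settles the graphs of large degree with $\mu\geq2$. It remains to prove the following.

\begin{proposition}\label{prop:mu1}
There are $\varepsilon_1>0$ and $k_1$ such that every distance-regular graph with $\mu=1$, $k\geq k_1$ and $\theta_1>(1-\varepsilon_1)k$ is an Odd graph or a doubled Odd graph.
\end{proposition}

We consider a sequence of distance-regular graphs $X$ with $\mu=1$, $k\to\infty$ and $\gamma=1-\theta_1/k\to0$, and show that all but finitely many terms are Odd or doubled Odd graphs. The words ``bounded'', $O(\cdot)$ and $o(\cdot)$ refer to this sequence, and we discard finitely many terms freely.

Since $\mu=1$, every edge lies in a unique maximal clique, called a \emph{line}, and every $4$-cycle lies in a line. Each line has $s+1$ points, where $s=\lambda+1$, and each point lies on $t+1$ lines. So $k=s(t+1)$ and $b_1=st\geq k/2$. For fixed $i$ we have $u_i\geq1-\gamma i^2=1-o(1)$. In particular $d\to\infty$, by Lemma~\ref{lem:decay}.

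\subsection{Short cycles and the local metric}

Let $h$ be the largest index with $b_h=b_1$. If $1\leq\dist(x,y)\leq h$, the neighbors of $y$ outside $B(x,y)$ fill exactly one line. So a path of length at most $h+1$ is a geodesic whenever its consecutive edges lie on distinct lines. Also $c_i=1$ for $i\leq h$. Indeed, two vertices $p,p'\in C(x,y)$ would lie on a line that meets both $A(x,p)$ and $B(x,p)$.

\begin{lemma}\label{lem:head}
We have $h\leq2$ and $t\to\infty$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:decay}, $u_{h+1}\geq(1-3\gamma)^{h+1}$ and $d\geq h+2$. Fix an edge $zz'$. For each $y$ with $\dist(z,y)=h$ and $\dist(z',y)=h+1$, choose
\[w\in B(z,y)\setminus B(z',y),\qquad w^*\in B(z',y).\]
This is possible since $b_h>b_{h+1}>0$. The vector $\xi_y=\bar w-\bar w^*$ satisfies $|\xi_y|^2\leq4$ and
\[\langle\xi_y,\bar z'-\bar z\rangle\geq(D_{h+2}-D_{h+1})/2\geq u_{h+1}/2.\]
By Bessel's inequality, at most $16/u_{h+1}^2$ of the vectors $\xi_y$ are pairwise orthogonal.

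Suppose that $h\geq3$, and put $l=\lfloor(h-1)/2\rfloor\geq h/4$. Fix a vertex $o$ at distance $h-l$ from $z$ and $h-l+1$ from $z'$. Consider the $b_1^l$ vertices $y$ as above that have distance $l$ from $o$. For two of them, $y\neq y_1$, the distance between $w\in B(z,y)$ and $w_1\in B(z,y_1)$ does not depend on $w$ and $w_1$. The reason is that they are joined by a path of length at most $2l+2\leq h+1$ with consecutive edges on distinct lines. So the vectors $\xi_y$ are pairwise orthogonal, and
\[(k/2)^{h/4}(1-3\gamma)^{2h+2}\leq16.\]
This is false for large $k$.

If $h=2$, use instead $s$ vertices $y$ on one line through a neighbor $o$ of $z$. The connecting paths have length $3$, so the same argument shows that $s$ is bounded. Hence $t\to\infty$.

Let $h=1$, and fix an edge $zy$. Join $z'\in B(y,z)$ to $w\in B(z,y)$ if $\dist(z',w)=2$. Each $z'$ is joined to $b_1-b_2\geq1$ vertices. It is joined to at most $t+1$ points of a given line through $y$, since the midpoints lie on distinct lines through $z'$. The same holds with the roles reversed. Some pair of lines carries at least $s/t$ joins.

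So if $s>2t(t+1)^2$, there are edges $z'z''$ and $ww_1$ with $\dist(z',w)=\dist(z'',w_1)=2$ and $\dist(z',w_1)=\dist(z'',w)=3$. The corresponding unit vectors have inner product $D_3-D_2$. By Lemma~\ref{lem:decay},
\[1\geq D_3-D_2\geq(1+1/t)(1-4\gamma).\]
Thus $s\leq2t(t+1)^2$ or $t\geq(1-4\gamma)/(4\gamma)$. In either case $t\to\infty$.
\end{proof}

\begin{lemma}\label{lem:few}
Fix $R$. If $1\leq\dist(x,y)\leq R$, then only boundedly many lines through $y$ contain a neighbor of $y$ outside $B(x,y)$. Moreover, $D_i=i+o(1)$ for $i\leq R$.
\end{lemma}
\begin{proof}
Let $i=\dist(x,y)$. Lemma~\ref{lem:decay} gives $b_i\geq ku_i/(R+1)^2$, so the number of lines meeting $B(x,y)$ tends to infinity. Suppose that there are $M=64R^2+1$ neighbors $w_l\notin B(x,y)$ on distinct lines. Choose $w_1^*,\dots,w_M^*\in B(x,y)$ on $M$ further lines.

The vectors $\bar w_l-\bar w_l^*$ are pairwise orthogonal and have length at most $2$. Each has inner product at least $u_i/2\geq1/4$ with $\bar x-\bar y$. This contradicts Bessel's inequality.

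Hence $b_i=(1-o(1))k$ and $c_i=o(k)$. The last assertion now follows from \eqref{eq:rec}.
\end{proof}

There are only finitely many metric spaces with a bounded number of points and bounded integer distances. So by Lemma~\ref{lem:few}, every bounded set of vertices with bounded mutual distances embeds in Euclidean space in such a way that
\[|x-y|^2=\dist(x,y)\]
holds \emph{exactly}. From now on we use these embeddings and drop the bars. Inner products of differences are given by \eqref{eq:four} with $\dist$ in place of $D$, so they lie in $\frac12\mathbb Z$.

Two directed edges $xx'$ and $yy'$ at bounded distance are \emph{parallel} if $x'-x=y'-y$, that is, if these unit vectors have inner product $1$. In this case $\dist(x',y')=\dist(x,y)=:i$ and $\dist(x,y')=\dist(x',y)=i+1$. If $i\geq1$, there are two geodesics from $x$ to $y'$. Thus
\begin{equation}\label{eq:parallel}
\text{parallel edges with initial vertices at distance }i\geq1\ \text{ force }\ c_{i+1}\geq2.
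\end{equation}

\subsection{Parallel edges}

\begin{lemma}\label{lem:nearest}
Let $i\leq5$ and $c_i=1$. If a line $\ell$ has distance $i$ from a vertex $x$, then only boundedly many points of $\ell$ have distance $i$ from $x$.
\end{lemma}
\begin{proof}
We use induction on $i$. For $i\leq1$ there is one such point. Let $i\geq2$, and suppose that there are unboundedly many nearest points $w$. For each, let $p(w)$ be the neighbor of $x$ on the geodesic to $w$. Every $p(w)$ has distance at most $i$ from a fixed nearest point. So by Lemma~\ref{lem:few}, unboundedly many $w$ have $p(w)$ on the same line $\ell'$ through $x$.

Join a point of $\ell'$ to a nearest point of $\ell$ if their distance is $i-1$. By induction this bipartite graph has bounded degrees, and it has unboundedly many edges. So it contains an induced matching $pw$, $p'w'$. Then there are two geodesics of length $i$ from $p$ to $w'$, contrary to $c_i=1$.
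\end{proof}

\begin{lemma}\label{lem:c5}
We have $c_5\geq2$.
\end{lemma}
\begin{proof}
Assume that $c_5=1$. By \eqref{eq:parallel}, there are no parallel edges whose initial vertices are distinct and at distance at most $4$.

Fix an edge $zz'$ and a vertex $o$ with $\dist(z,o)=h-1$ and $\dist(z',o)=h$. Choose vertices $y_1,y_2,\ldots\in B(z',o)$ on distinct lines, and $w_i\in B(z,y_i)\setminus B(z',y_i)$. We take a sufficiently large constant number of indices. By Ramsey's theorem we may pass to a large subset on which each distance considered below depends only on the relative order of the indices involved.

By Lemma~\ref{lem:few}, $\dist(w_i,y_l)=3$ for $i\neq l$. Hence
\[\langle w_i-y_i,w_l-y_l\rangle=(4-\dist(w_i,w_l))/2.\]
Each vector $w_i-y_i$ has inner product at least $1/2$ with $z'-z$, so these vectors are not pairwise orthogonal. They are not parallel either. Therefore $\dist(w_i,w_l)=3$ for $i\neq l$.

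For $i<l$, let $w_i,p_{il},q_{il},w_l$ be the geodesic, and apply Ramsey's theorem again. For fixed $i$, the vertices $p_{il}$ lie on distinct lines through $w_i$, or are distinct points of one line, or coincide.

\smallskip\noindent\textbf{Case 1: they lie on distinct lines.} By Lemma~\ref{lem:few}, $\dist(p_{il},w_{l'})=4$ for $l'>i$, $l'\neq l$. Let $l$ be one of the last five indices, and let $v$ be $w_l$ minus the average of the other four $w_{l'}$. Then $|v|^2=15/8$, and $\langle p_{il}-w_i,v\rangle=1$ for every earlier index $i$. The sum of $16$ of the unit vectors $p_{il}-w_i$ has squared length at least $16^2\cdot8/15>16\cdot17/2$. So two of them have inner product greater than $1/2$, and are parallel. This is a contradiction.

\smallskip\noindent\textbf{Case 2: they are distinct points of one line.} By Lemma~\ref{lem:nearest}, $\dist(p_{il'},w_l)=3$ for $l'\neq l$. Fix late indices $l<l'$ and put $r_i=p_{il}-p_{il'}$. Then $\langle r_i,w_l-w_{l'}\rangle=1$ and $|w_l-w_{l'}|^2=3$. So four of the unit vectors $r_i$ cannot have pairwise non-positive inner products. Hence for $i<i'$,
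\[0<2\langle r_i,r_{i'}\rangle=\dist(p_{il},p_{i'l'})+\dist(p_{il'},p_{i'l})-2\dist(p_{il},p_{i'l}).\]
By Lemma~\ref{lem:nearest}, all but boundedly many points of the line through $w_{i'}$ and $p_{i'l}$ have the same distance from $p_{il}$. So the first two terms on the right are equal, and $\langle r_i,r_{i'}\rangle=1$. This gives parallel edges whose initial vertices $p_{il'}\neq p_{i'l'}$ have distance at most $4$, a contradiction.

\smallskip\noindent\textbf{Case 3: they coincide.} Write $p_{il}=p_i$. Applying the first two cases at the other end of the geodesics, we may also assume that $q_{il}=q_l$. The $p_i$ are distinct, the $q_l$ are distinct, and $p_i\sim q_l$ for $i<l$. As $\mu=1$, after discarding a few indices at the ends all $p_i$ lie on one line.

The vectors $w_i-p_i$ are pairwise orthogonal, and $w_i-p_i$ is orthogonal to $p_1-p_i$. By Bessel's inequality, all but boundedly many of them are orthogonal to $o-p_1$, and hence to $o-p_i$. For such $i$ we get $\dist(o,p_i)=\dist(o,w_i)-1=1$, so $p_i=y_i$. But the $y_i$ are pairwise non-adjacent, a contradiction.
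\end{proof}

\begin{lemma}\label{lem:odd}
We have $a_1=a_2=a_3=0$ and $c_3=c_4=2$.
\end{lemma}
\begin{proof}
Call two vertices $y,z$ at bounded distance \emph{aligned} if all but $o(k)$ edges starting at $y$ are parallel to edges starting at $z$. Distinct edges starting at the same vertex are not parallel. So alignment is symmetric, and it is transitive along chains of bounded length. By \eqref{eq:parallel}, adjacent vertices are not aligned.

Let $j$ be least with $c_{j+1}\geq2$. By Lemma~\ref{lem:c5}, $2\leq j\leq4$. We show that any two vertices $y,z$ at distance $j$ are aligned.

Let $m$ be the unique vertex of $C(y,z)$. For $w\in B(z,y)$ there is a vertex $w'\in C(w,z)$ other than $m$. If $w'\in B(y,z)$, then $yw$ and $zw'$ are parallel. Otherwise $w'\in A(y,z)$ and $w\in A(w',y)$. We claim that this happens for only $O(s)$ vertices $w$.

By Lemmas~\ref{lem:few} and~\ref{lem:nearest}, for vertices $x,x'$ at distance $j$ the set $A(x,x')$ has only boundedly many points off the line through $x'$ that meets $C(x,x')$. If $w'$ is off the line $zm$, there are thus $O(1)$ choices for $w'$, and then $O(s)$ choices for $w$. If $w'$ is on the line $zm$, the geodesics from $y$ to $w'$ and to $z$ begin with the same edge, and $w$ is not on the line of that edge. So there are at most $s$ choices for $w'$, and then $O(1)$ choices for $w$. This proves the claim. Since $s=o(k)$ and $b_j=(1-o(1))k$, the vertices $y$ and $z$ are aligned.

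Two vertices of $B(y,m)$ on distinct lines are both aligned with $y$, so they are aligned with each other. By \eqref{eq:parallel}, $c_3\geq2$. Hence $j=2$, and all pairs at distance $2$ are aligned.

If $a_2>0$, two adjacent vertices have distance $2$ from a third one, and so are aligned. Thus $a_2=0$. A triangle on an edge $zw$ with $\dist(y,z)=1$ and $w\in B(y,z)$ would give $a_2>0$, so $a_1=0$. Suppose that adjacent vertices $y,y_1$ have distance $3$ from $z$, and let $v,v_1$ be neighbors of $z$ on geodesics to them. Then $y,v,v_1,y_1$ is a chain of aligned vertices, which is impossible. So $a_3=0$.

For $\dist(y,z)=2$ and $w\in B(z,y)$, each of the $c_3-1$ vertices $w'$ above now gives an edge parallel to $yw$. Hence $c_3=2$. Finally, if $c_4>c_3$, the same argument with $a_3=0$ shows that vertices at distance $3$ are aligned. Then so are adjacent vertices. Hence $c_4=2$.
\end{proof}

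\begin{proof}[Proof of Proposition~\ref{prop:mu1}]
By Lemma~\ref{lem:odd}, $X$ has no odd cycle of length less than $9$. Let $X_2$ be a component of the distance-$2$ graph of $X$.

The neighbors of $x$ in $X_2$ form $k$ cliques $N(y)\setminus\{x\}$, $y\in N(x)$, which we call rows. Since $c_3=2$, a vertex $z$ in the row of $y$ is $X_2$-adjacent to exactly one vertex $z_1$ in the row of $y_1\neq y$. By \eqref{eq:four}, this adjacency holds exactly when $yz$ and $y_1z_1$ are parallel. Parallelism is transitive, so $X_2$ is locally $L(K_{k,k-1})$. Two vertices at distance $2$ in $X_2$ have distance $4$ in $X$, and they have $c_3c_4=4$ common neighbors in $X_2$. By Theorem~\ref{thm:grid}, $X_2=J(2k-1,k-1)$.

Each set $N(y)$ contained in $X_2$ is a maximal clique of size $k$. So it consists of the $(k-1)$-subsets of a $k$-set $U(y)$. Distinct vertices $y$ give distinct sets, and every $k$-set occurs, since each vertex of $X_2$ lies in exactly $k$ such cliques. If $X$ is bipartite, this says that $X$ is the doubled Odd graph.

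Otherwise $X_2$ contains all vertices of $X$. The map sending $y$ to the complement of $U(y)$ is then an automorphism of $J(2k-1,k-1)$, so it is induced by a permutation $\omega$ of the ground set \cite[Theorem 9.1.2]{BCN}. Thus $x\sim y$ in $X$ if and only if $x\cap\omega(y)=\emptyset$. Symmetry of adjacency gives $\omega^2=1$, and $\omega$ has a fixed point because $2k-1$ is odd. By Lemma~\ref{lem:twist}, $\omega=1$ and $X$ is the Odd graph.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Choose $0<\varepsilon\leq\min(0.0065,\varepsilon_1)$ so small that every distance-regular graph with $3\leq k<\max(k_0,k_1)$ has $\theta_1\leq(1-\varepsilon)k$. This is possible by Theorem~\ref{thm:BI}. Let $X$ satisfy $\theta_1>(1-\varepsilon)k$.

If $d=1$, then $\theta_1=-1$. If $d=2$, then $\theta_1\theta_2=\mu-k$ and $\theta_2\leq-\sqrt2$, so $\theta_1<k/\sqrt2$. Hence $d\geq3$. If $k=2$, then $X$ is a polygon. Otherwise $k\geq\max(k_0,k_1)$. If $\mu=1$, apply Proposition~\ref{prop:mu1}. If $\mu\geq2$, then $\theta_1+1>(1-\varepsilon)b_1$, and Theorem~\ref{thm:stable} applies.
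\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
The gap $k-\theta_1$ equals $q$ for graphs with the parameters of $H(m,q)$, $n$ for $J(n,m)$, $2(n-1)$ for the halved $n$-cube, and $1$ for the doubled Odd graphs. In each case it is at least $k/d$. The folded graphs and the Odd graphs are quotients of these. Passing to the quotient does not decrease the gap, and it divides the diameter by at most $3$. So $c=\min(\varepsilon,1/3)$ works.
\end{proof}

\begin{remark}
By Theorem~\ref{thm:BI}, the degree assumption in Theorem~\ref{thm:stable} can be traded for a smaller constant. That is, there is an $\varepsilon>0$ such that every distance-regular graph with $d\geq3$, $\mu\geq2$ and $(1-\varepsilon)b_1\leq\theta_1+1<b_1$ is a folded cube, a folded Johnson graph or a folded halved cube.
\end{remark}

\section{Outlook: the optimal constants}

We have not computed $k_0$, and our proof gives no explicit value of $\varepsilon$ in Theorem~\ref{thm:gap}. The constant $0.0065$ in Theorem~\ref{thm:stable} is dictated by Theorem~\ref{thm:BN}, and we do not expect it to be optimal.

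The graphs defined over the field with two elements show how far the results could be extended. The Grassmann graphs over this field satisfy $\theta_1+1=b_1/2$, and for the doubled Grassmann graphs $\theta_1/k$ tends to $1/\sqrt2$. This suggests the following statement, which we leave open.

\begin{conjecture}
For every $\delta>0$, the following hold with finitely many exceptions.
\begin{enumerate}
\item A distance-regular graph with $d\geq3$, $\mu\geq2$ and $\theta_1+1\geq(\frac12+\delta)b_1$ belongs to one of the seven families of Theorem~\ref{thm:stable}.
\item A distance-regular graph with $\theta_1\geq(\frac1{\sqrt2}+\delta)k$ belongs to one of the ten families of Theorem~\ref{thm:gap}.
\end{enumerate}
\end{conjecture}

\end{document}
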